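\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\FH}{\mathbf{H}}
\newcommand{\FX}{\mathbf{X}}
\newcommand{\FY}{\mathbf{Y}}
\newcommand{\Fx}{\mathbf{x}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
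\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\vps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vr}{\varrho}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\av}[1]{\overline{#1}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\begin{document}

\title[Instability of uniform shear flow]{Instability and clustering of the uniform shear flow for the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The uniform shear flow is an exact solution of the Boltzmann equation in which a gas of constant density is heated by viscous friction. We prove that it is nonlinearly unstable to long waves in the direction of the vorticity. An arbitrarily small density ripple grows until almost all the mass lies in a slab of arbitrarily small relative volume, although the collisions are elastic and there is no force or thermostat. For a fixed flow perturbed at time zero, we prove this for cutoff Maxwell molecules at small shear rates, including the self-similar flow of Duan and Liu, and for cutoff hard potentials of exponent $\ga<13/14$ at any shear rate and high initial temperature. For the remaining hard potentials, including hard spheres, we obtain the same clustering from small perturbations applied at a late time, and unbounded amplification of perturbations applied at time zero.
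\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Brief background}
A gas in \emph{uniform shear flow} (USF) has constant density, uniform temperature and bulk velocity $(\al x_2,0,0)$, and viscous friction heats it without end. Since Galkin \cite{Ga} and Truesdell \cite{Tr}, this flow has been the basic exact example of a Boltzmann gas driven away from equilibrium; see \cite{GS}. Whether it describes a large sample of gas depends on its stability under disturbances that vary in space. Duan and Liu \cite{DL} constructed the self-similar USF for Maxwell molecules and proved that it attracts small perturbations in a periodic box of fixed size.

We show that the USF is unstable when the box is long in the direction $x_3$ of the vorticity, and we follow the instability far into the nonlinear regime. The gas separates into a thin, cold, dense slab and a hot, nearly empty remainder. The mechanism is as follows. The heat produced per unit volume is $\al^2$ times the viscosity, and the viscosity of a dilute gas increases with the temperature and does not depend on the density. At uniform pressure, a warmer layer therefore receives more heat, expands and becomes warmer still.

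\subsection{Boltzmann equation near the USF}
The function $F(t,x_3,v-\al x_2e_1)$ solves the three-dimensional Boltzmann equation if and only if $F=F(t,z,v)$ solves
\begin{equation}\label{be}
\pa_tF+v_3\pa_zF-\al v_2\pa_{v_1}F=Q(F,F).
\end{equation}
We take $z\in\R/L\mathbb{Z}$. The USF corresponds to solutions independent of $z$. The collision operator is
\[
Q(f,g)=Q^+(f,g)-Q^-(f,g)=\int_{\R^3}\int_{\S^2}B\,[f(v_*')g(v')-f(v_*)g(v)]\,d\om dv_*,
\]
with $v'=v+[(v_*-v)\cdot\om]\om$ and $v_*'=v+v_*-v'$. With $\theta$ the angle between $v-v_*$ and $\om$, we assume
\begin{equation}\label{ker}
B=|v-v_*|^\ga B_0(|\cos\theta|),\qquad 0\le\ga\le1,\qquad 0<B_0(|\cos\theta|)\le C|\cos\theta|\ \ \text{a.e.}
\end{equation}
Maxwell molecules correspond to $\ga=0$, and hard spheres have $\ga=1$.

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. For a Maxwellian $M$ we put $\CL_Mg=-Q(M,g)-Q(g,M)$. Multiplying $B$ by a constant only changes the units of $t$, $z$ and $\al$, so we normalize the viscosity at unit temperature by
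\begin{equation}\label{visc}
\int_{\R^3}v_1v_2\,\CL_\mu^{-1}(v_1v_2\mu)\,dv=\frac32 .
\end{equation}
A function is called \emph{symmetric} if it is invariant under $(v_1,v_2,v_3)\mapsto(-v_1,-v_2,v_3)$. Equation \eqref{be} preserves this property. All our solutions are symmetric, so their mean velocity is parallel to $e_3$.

\subsection{Self-similar formulation and fluid equations}
We use throughout the exponents
\begin{equation*}
\si=1-\frac\ga2,\qquad \ka=\frac{1+\ga}{2},\qquad \la=\frac35\si .
\end{equation*}
Let $c_\al=1$ if $\ga>0$. If $\ga=0$, let $c_\al=1+O(\al^2)$ be the positive root of
\begin{equation}\label{cal}
c_\al\Big(\frac23+c_\al\al^2\Big)^2=\frac49 .
\end{equation}
Define a new time $\ell$ by $d\ell/dt=c_\al\al^2e^{-\ga\ell/2}$ and $\ell(0)=0$, so that $e^\ell$ is a reference temperature. Set
\[
F(t,z,v)=e^{-3\ell/2}f(\ell,Z,\xi),\qquad Z=\frac{2\pi z}{L}\in\T=\R/2\pi\mathbb{Z},\qquad \xi=e^{-\ell/2}v .
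\]
Then \eqref{be} becomes
\begin{equation}\label{sbe}
\CB f=Q(f,f),\qquad \CB=c_\al a^2\CD-a\,\xi_2\pa_{\xi_1},\qquad
\CD f=\pa_\ell f+\La\xi_3\pa_Zf-\tfrac12\nabla_\xi\cdot(\xi f),
\end{equation}
where
\begin{equation*}
a=\al e^{-\ga\ell/2},\qquad \La=\frac{2\pi}{Lc_\al\al^2}\,e^{\ka\ell}.
\end{equation*}
Here $a$ is the shear rate in units of the collision frequency, and $\La$ compares the heating time with the time that sound needs to cross the box. We also use the translate $s$ of $\ell$ defined by $\La=e^{\ka s}$.

Let $M_U$ be the Maxwellian with density $\rho$, velocity $ue_3$ and temperature $T$, where $U=(\rho,u,T)$. Write $p=\rho T$ and $E=\frac12\rho u^2+\frac32p$. As $a\to0$, equation \eqref{sbe} leads to the Euler system with viscous heating
\begin{equation}\label{eul}
\left\{\begin{aligned}
&\rho_s+\La(\rho u)_Z=0,\\
&(\rho u)_s+\tfrac12\rho u+\La(\rho u^2+p)_Z=0,\\
&E_s+E+\La((E+p)u)_Z=\tfrac32T^\si .
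\end{aligned}\right.
\end{equation}
The USF is its constant solution $(1,0,1)$.

\subsection{Main results}
Let $w=\lag v\rag^l=(1+|v|^2)^{l/2}$. The number $l\ge l_0$ is fixed, and $l_0$ depends only on $B$; see Lemma \ref{lem.coe}. We use the spaces
\[
\FH=L^2(w^2dv),\qquad \FX=L^2(\lag v\rag^\ga w^2dv),\qquad \FY=L^2(\lag v\rag^{-\ga}w^2dv).
\]
Solutions are taken in the class $C_tH^1_z\FH\cap L^2_tH^1_z\FX$. Those constructed below are unique in this class.

We say that a density $\rho$ on a circle is \emph{$\vps$-clustered} if some arc of relative length at most $\vps$ carries at least the fraction $1-\vps$ of the total mass. A profile $F_*=F_*(v)$ is \emph{admissible} if it is non-negative and symmetric and satisfies $\int[1,v,|v|^2]F_*\,dv=[1,0,3]$. The USF with initial value $F_*$ has density identically one. We perturb it by a density ripple:
\begin{equation}\label{data}
F(0,z,v)=\Big(1+\de_1\cos\frac{2\pi z}{L}\Big)F_*(v).
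\end{equation}

\begin{theorem}\label{thm1}
Assume \eqref{ker} with $0\le\ga<13/14$, and let $0<\vps<1$. There is $\al_0>0$, independent of $\vps$ if $\ga>0$, with the following property. Let $0<\al\le\al_0$, and let $F_*$ be admissible with $\|F_*-\mu\|_\FH\le\al_0$. For every $\de_0>0$ there is $L_0$ such that for every $L\ge L_0$ there are $\de_1\in(0,\de_0)$ and $t_*>0$ for which the problem \eqref{be}, \eqref{data} has a non-negative solution on $[0,t_*]$ whose density at time $t_*$ is $\vps$-clustered.
\end{theorem}

\begin{remark}
We comment on Theorem \ref{thm1}.
\begin{itemize}
\item[(a)] The USF is fixed before the size $\de_0$ of the perturbation is chosen. Thus the theorem is an instability statement in the sense of Lyapunov for perturbations that are bounded in $z$. The derivatives in $z$ of the perturbation are small as well.

\item[(b)] For $\ga=0$ and small $\al$ one may take for $F_*$ the self-similar profile $G$ of \cite{DL}. By Theorems 1.1 and 1.2 there, $G\ge0$ and $\|G-\mu\|_\FH\le C\al$, and $G$ is symmetric by uniqueness. There is no conflict with the stability theorem of \cite{DL}, which concerns perturbations in $x_1$ with a fixed period.

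\item[(c)] For $\ga>0$ the smallness of $\al$ is only a normalization. If $F$ solves \eqref{be}, then $T_0^{-3/2}F(T_0^{\ga/2}t,T_0^{(\ga-1)/2}z,T_0^{-1/2}v)$ solves it with shear rate $T_0^{\ga/2}\al$. Hence the theorem applies at \emph{every} shear rate, provided that the initial temperature is high enough.

\item[(d)] The proof identifies the final state. The gas is close to a local Maxwellian with nearly uniform pressure. As a function of the mass coordinate $m\in\T$, its specific volume is close to a multiple of $(1+q\cos m)^{-1/\si}$, with $q$ near $1$. As $L\to\infty$, the time $t_*$ is of order $L^{\ga/(1+\ga)}$ if $\ga>0$, and of order $\log L$ if $\ga=0$.
\end{itemize}
\end{remark}

The second result includes hard spheres.

\begin{theorem}\label{thm2}
Assume \eqref{ker} with $0\le\ga\le1$.
\begin{itemize}
\item[(i)] For all $\vps,\de_0>0$ there are $\al_1,\La_1>0$ with the following property. If $0<\al\le\al_1$ and $L=2\pi/(c_\al\La_1\al^2)$, there is a smooth symmetric $F_0\ge0$ with $\sup_z\|F_0(z)-\mu\|_\FH\le\de_0$ such that \eqref{be} has a non-negative solution with initial value $F_0$ up to a time at which its density is $\vps$-clustered.
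\item[(ii)] If $\ga>0$, there is $\al_0>0$ with the following property. Let $\al$ and $F_*$ be as in Theorem \ref{thm1}, and let $K>0$. For all sufficiently small $\de_1>0$, and all $L$ sufficiently large depending on $\de_1$, the solution of \eqref{be}, \eqref{data} exists up to a time $t_*$ at which $\sup_z|\rho(t_*,z)-1|\ge K\de_1$.
\end{itemize}
\end{theorem}

\begin{remark}
We comment on the scope of Theorem \ref{thm2}.
\begin{itemize}
\item[(a)] For $\ga>0$, the temperature of a USF as in (ii) tends to infinity and its rescaled profile tends to $\mu$. This follows from Section \ref{sec.early} for data independent of $z$; see also \cite{DL2,Ke}. By the scaling above, part (i) says that such a flow is destroyed by an arbitrarily small perturbation applied at a sufficiently late time.

\item[(b)] For $13/14\le\ga\le1$ we do not prove that a small perturbation applied at time zero leads to clustering. Such a perturbation also emits sound. The quantity that measures the steepening of this sound grows at rate $(8\ga-1)/20$ in $s$, while the instability grows at rate $\la$. The first rate is the smaller one exactly when $\ga<13/14$. Beyond this value we expect weak shocks, which our method does not treat. We also make no claim about times after $t_*$.
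\end{itemize}
\end{remark}

\subsection{Literature}
Homoenergetic solutions were constructed by Cercignani \cite{Ce} and studied systematically by James, Nota and Vel\'azquez \cite{JNV}. Their large time behavior is treated in \cite{BNV,DL} for Maxwell molecules and in \cite{DL2,Ke} for hard potentials.

The rigorous results on spatially varying perturbations that we know are all stability results. Besides \cite{DL}, they include the thermostated problem on a fixed torus \cite{DL3}, the sheared Vlasov--Poisson--Boltzmann system \cite{CZ}, and the small-data theory of Liu, Peng and Zou \cite{LPZ}. The introduction of \cite{LPZ} also describes the work of Duan, Liu and Shen on periodic perturbations. To our knowledge, no instability of the USF has been proved before for the Boltzmann equation. Duan and Liu \cite{DL} ask about perturbations depending on $(x_1,x_2)\in\T\times\R$. That problem is not treated here, and our results show that no stability theorem for it can extend to a gas that is unbounded in $x_3$.

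In physics, Lee, Dufty, Montanero, Santos and Lutsko \cite{LDMSL} found a long-wave instability of a thermostated USF along the velocity gradient, using hydrodynamic equations and a model kinetic equation. Our mechanism is a case of the isobaric thermal instability of Field \cite{Fi}. Isobaric reductions in mass coordinates are familiar in the theory of radiative condensations \cite{Me}. Banding in the vorticity direction occurs in hydrodynamic models of sheared granular matter \cite{SA}, where the collisions dissipate energy.

\subsection{Strategy of the proof}
The solution passes through three stages, distinguished by the size of $\La$.
\begin{itemize}
\item While $\La\ll1$ the gas has no time to move. Denser layers heat more slowly, so the density ripple creates a temperature ripple. This stage lasts about $\log L$ units of $\ell$, and the estimates must be uniform in $L$. Since short waves leave the stage earlier than long ones, derivatives are lost, and we use analytic norms in the spirit of Nishida \cite{Ni}. For $\ga>0$ the quantity $T\rho^{2/\ga}$ relaxes to one. For $\ga=0$ we use instead a second moment that is exactly conserved along the rescaled USF.

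\item When $\La\sim1$ the gas starts to move. The linearization of \eqref{eul} is solved by a hypergeometric function. Its asymptotics show that the ripple does excite the unstable mode, which grows like $e^{\la s}$.

\item When $\La\gg1$ the pressure is nearly uniform, and \eqref{eul} reduces to an explicitly solvable equation whose solutions concentrate all the mass. To justify this reduction we separate the sound waves, as in the low Mach number limit with large entropy variations \cite{MS}, and we determine their growth rate by a modified energy.
\end{itemize}
For a fixed amplitude, the last two stages occupy a bounded interval of $s$, on which a Hilbert expansion applies. The shear produces terms that grow in velocity. As in \cite{DL}, we handle them by the decomposition of Caflisch \cite{Ca} into a Gaussian part and a polynomially decaying part, together with a large-velocity estimate of the type of \cite{AEP}.

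\subsection{Organization of the paper}
Section \ref{sec.basic} contains the estimates on the collision operator. In Section \ref{sec.fluid} we prove clustering for \eqref{eul}. Section \ref{sec.hyd} justifies \eqref{eul} on bounded intervals of $s$, and Section \ref{sec.early} treats the first stage. The theorems are proved in Section \ref{sec.proof}.

\subsection{Notations}
\begin{itemize}
\item $C$ and $c$ denote large and small positive constants that may change from line to line. We write $\tQ(f,g)=Q(f,g)+Q(g,f)$, and similarly $\tQ^+$. The indicator function of $\{|v|\le N\}$ is $\chi_N$, and $\av f$ is the mean of $f$ over $\T$.
\item A function of $v$ is \emph{microscopic} if its moments against $1,v,|v|^2$ vanish. In particular $Q(f,f)$ and $\tQ(f,g)$ are microscopic.
\item $\|\cdot\|_M$ and $\|\cdot\|_{M,\pm}$ are the norms of $L^2(M^{-1}dv)$ and $L^2(\lag v\rag^{\pm\ga}M^{-1}dv)$. We write $g^\perp$ for the orthogonal projection of $g\in L^2(M^{-1}dv)$ onto the microscopic functions.
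\end{itemize}

\section{Basic estimates}\label{sec.basic}

In this section $M$ ranges over a compact set of Maxwellians, and constants may depend on this set. The collision frequency $\nu_M=\iint BM(v_*)\,d\om dv_*$ is comparable to $\lag v\rag^\ga$. We use two classical facts; see \cite{Gr,Guo}. First, $\CL_M$ is symmetric in $L^2(M^{-1}dv)$, it vanishes on $\{1,v,|v|^2\}M$, and
\begin{equation}\label{gap}
\int_{\R^3}\CL_Mg\,g\,M^{-1}dv\ge c\|g^\perp\|_{M,+}^2 .
\end{equation}
Second, if $S$ is microscopic and $\|\lag v\rag^jS\|_\mu<\infty$ for all $j$, then $\CL_\mu^{-1}S$ has the same properties.

The first lemma is a variant of \cite[Proposition 3.1]{AEP} and \cite[Proposition 3.1]{DL}.

\begin{lemma}\label{lem.pt}
For $l\ge3$ one has
\[
Q^+(w^{-2},w^{-2})\le C_l\lag v\rag^\ga w^{-2},\qquad
\limsup_{|v|\to\infty}\frac{w^2\,\tQ^+(M,w^{-2})}{\nu_M}\le\frac{C_B}{l-1}.
\]
The limit is uniform in $M$, and $C_B$ depends only on $B$.
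\end{lemma}

\begin{proof}
Use $y_1=v'-v$ and $y_2=v_*'-v$ as variables. Then $d\om dv_*=2|y_1|^{-1}\de(y_1\cdot y_2)\,dy_1dy_2$ and $B\le C|y_1||y_1+y_2|^{\ga-1}$. The resulting bound is symmetric in $y_1$ and $y_2$. For $f,g\ge0$ we thus get the Carleman-type inequality
\begin{equation}\label{carl}
\tQ^+(f,g)(v)\le C\int_{\R^3}f(y)|v-y|^{\ga-2}\int_{\Pi(v,y)}g\,d\Pi\,dy,
\end{equation}
where $\Pi(v,y)$ is the plane through $v$ orthogonal to $v-y$.

One of $|v'|$ and $|v_*'|$ is at least $|v|/\sqrt2$. So for the first estimate we may apply \eqref{carl} with $f=w^{-2}$ and $g=w^{-2}\mathbf 1_{|\cdot|\ge|v|/\sqrt2}$. The inner integral is then at most $C_l\lag v\rag^{2-2l}$, and the estimate follows.

For the second estimate, take $f=M$ and $g=w^{-2}$. The inner integral equals $\pi(l-1)^{-1}\lag d\rag^{2-2l}$, where $d$ is the distance of the plane from the origin. We have $|v|^2-|y|^2\le d^2\le|v|^2$. Hence $\lag v\rag/\lag d\rag$ is at most $\lag y\rag$, and it tends to $1$ as $|v|\to\infty$ for bounded $y$. This gives $w^2\tQ^+(M,w^{-2})\le C(l-1)^{-1}|v|^\ga(\int M+o(1))$. Finally, $|v|^{-\ga}\nu_M\to\int M\int B_0\,d\om$.
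\end{proof}

\begin{lemma}\label{lem.coe}
There is $l_0\ge6$, depending only on $B$, such that for $l\ge l_0$
\begin{align}
\|Q^\pm(f,g)\|_\FY&\le C\big(\|f\|_\FH\|g\|_\FX+\|f\|_\FX\|g\|_\FH\big),\label{bil1}\\
\|Q^\pm(f,g)\|_{M,-}&\le C\big(\|f\|_M\|g\|_{M,+}+\|f\|_{M,+}\|g\|_M\big).\label{bil2}
\end{align}
Moreover, there is $N>0$ such that
\begin{equation}\label{coe}
\big((\CL_M+N\chi_N)f,f\big)_\FH\ge c\|f\|_\FX^2 .
\end{equation}
The same inequality holds with $\CL_Mf$ replaced by $\nu_Mf-\tQ^+(M,f)$.
\end{lemma}

\begin{proof}
Let $m=w^{-2}$ or $m=M$. By the change of variables $(v,v_*)\mapsto(v',v_*')$ and the Cauchy--Schwarz inequality,
\[
\Big|\int Q^+(f,g)\frac hm\,dv\Big|\le\Big(\iiint B\,\frac{f^2}{m}(v_*)\frac{g^2}{m}(v)\Big)^{1/2}\Big(\int\frac{h^2}{m^2}\,Q^+(m,m)\,dv\Big)^{1/2}.
\]
In both cases $Q^+(m,m)\le C\lag v\rag^\ga m$. Also $B\le C(\lag v\rag^\ga+\lag v_*\rag^\ga)$. This proves \eqref{bil1} and \eqref{bil2} for $Q^+$, and the bounds for $Q^-$ are immediate. The same argument gives
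\[
\big|(\tQ^+(M,f),f)_\FH\big|\le2\Big(\int\nu_Mf^2w^2\Big)^{1/2}\Big(\int f^2w^4\,\tQ^+(M,w^{-2})\Big)^{1/2}.
\]
Choose $l_0$ with $C_B/(l_0-1)<1/64$. By Lemma \ref{lem.pt}, the right side is then at most $\frac12\int\nu_Mf^2w^2+C\|\chi_Nf\|_\FH^2$ for some $N$. The remaining term satisfies
\[
|(Q^-(f,M),f)_\FH|\le C\Big(\int\lag v\rag|f|\Big)^2\le\frac14\int\nu_Mf^2w^2+C\|\chi_Nf\|^2_\FH
\]
for large $N$. Increasing $N$ once more gives \eqref{coe}.
\end{proof}

Let $\mathscr S$ denote the Schwartz class. Set $\Phi=-\CL_\mu^{-1}(v_1v_2\mu)$ and
\begin{equation}\label{f1}
f_1[U](\xi)=T^{-(3+\ga)/2}\,\Phi\Big(\frac{\xi-ue_3}{\sqrt T}\Big).
\end{equation}
This function is microscopic, and it is odd in $\xi_1$ and in $\xi_2$. By scaling and \eqref{visc},
\begin{equation}\label{f1eq}
\CL_{M_U}f_1=\xi_2\pa_{\xi_1}M_U,\qquad\int_{\R^3}\xi_1\xi_2f_1\,d\xi=-\frac32T^\si .
\end{equation}

\begin{lemma}\label{lem.inv}
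The operator $\CL_\mu$ is an isomorphism between the microscopic subspaces of $\FX$ and $\FY$. Its inverse and $Q$ preserve the class $\sqrt\mu\,\mathscr S$. For every $l\ge l_0$, the functions $f_1[U]$ and $\nabla_\xi f_1[U]$ are analytic in $U$ near $(1,0,1)$ with values in $\FX$.
\end{lemma}

\begin{proof}
Let $S\in\FY$ be microscopic. By \eqref{coe} we can solve $(\CL_\mu+N\chi_N)g_1=S$ in $\FX$. Then $\chi_Ng_1$ is microscopic and has compact support, so \eqref{gap} gives a solution of $\CL_\mu g_2=N\chi_Ng_1$. The sum $g_1+g_2$, corrected by an element of the kernel, is a microscopic preimage of $S$.

Conversely, let $g\in\FX$ satisfy $\CL_\mu g=0$. Then $(\CL_\mu+N\chi_N)g=N\chi_Ng$. The operator on the left is coercive in both $\FH$ and $L^2(\mu^{-1}dv)$, so $\|g\|_{\mu,+}<\infty$. If $g$ is microscopic, \eqref{gap} gives $g=0$.

By \eqref{bil1} and a Neumann series, $\CL_M^{-1}$ depends analytically on the five parameters of $M$ near $\mu$. This gives the analyticity of $f_1$. It also gives that of $\nabla_\xi f_1$, since a translation in $\xi$ amounts to a change of the mean velocity. For the same reason, if $S\in\sqrt\mu\,\mathscr S$, then $g=\CL_\mu^{-1}S$ has all its derivatives in $\FX$, and $\CL_\mu\pa_ig=\pa_iS+\tQ(\pa_i\mu,g)$. The Leibniz rule for $Q$, the inequality $\lag v\rag\le\lag v'\rag\lag v_*'\rag$, estimate \eqref{bil2} and the second classical fact now prove the assertions on $\sqrt\mu\,\mathscr S$ by induction on the order of differentiation.
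\end{proof}

\begin{lemma}\label{lem.loc}
Let $M=M(Z)$ be a smooth local Maxwellian, and let $a\le1$. There is $\eta>0$, depending only on the range and the $C^2$ norm of the parameters of $M$, with the following property. If $\|f_0-M\|_{H^1_Z\FH}\le\eta$, then \eqref{sbe} has a unique solution with initial value $f_0$ in $C_\ell H^1_Z\FH\cap L^2_\ell H^1_Z\FX$, on an interval whose length depends only on the same quantities and on the coefficients of $\CB$. If $f_0$ is non-negative or symmetric, so is $f$. For $M=\mu$ the same holds with $H^1_Z$ replaced by the analytic spaces of Section \ref{sec.early}.
\end{lemma}

\begin{proof}
Use the time variable $\int(c_\al a^2)^{-1}d\ell$. The function $g=f-M$ solves $\CB g+\CL_Mg=Q(g,g)-\CB M$. The transport terms are handled along characteristics, and they contribute at most $C\|g\|_\FH^2$ to the energy identity. By \eqref{coe}, applied first to $g$ and then to $\pa_Zg$, the linear problem with source $S$ satisfies
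\[
\|g\|_{L^\infty H^1_Z\FH}+\|g\|_{L^2H^1_Z\FX}\le C\big(\|g(0)\|_{H^1_Z\FH}+\|S\|_{L^2H^1_Z\FY}\big)
\]
on intervals of length at most one. By \eqref{bil1} we get a contraction for small data and short times. Any other solution stays close to this one for a short time, by continuity, and so coincides with it. The symmetry follows from uniqueness. The analytic case is identical.

The negative part $f_-$ satisfies
\[
\CB f_-+\nu_Mf_--\tQ^+(M,f_-)\le\tQ^+(|g|,f_-)+Q^-(|g|,f_-).
\]
We test this with $f_-w^2$ and apply Lemma \ref{lem.coe}. Since $\sup_Z\|g\|_\FH$ is small, we obtain
\[
\frac{d}{dt}\|f_-\|^2_{L^2_Z\FH}\le C\big(1+\sup_Z\|g\|^2_\FX\big)\|f_-\|^2_{L^2_Z\FH}.
\]
Hence $f_-=0$ if this holds initially.
\end{proof}

\section{The fluid problem}\label{sec.fluid}

Fix $s_0\in\R$ and $C_0>0$. A smooth solution $U$ of \eqref{eul} on $(-\infty,s_0]$ with $\av\rho=1$ is called \emph{$\de$-ancient} if there is $U_-=U_-(Z)$ such that
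\begin{equation}\label{anc}
\|U(s)-U_-\|_{H^5}\le C_0\de\La(s),\qquad
\big\|U_--(1,0,1)-\de\big(\tfrac\ga2,0,-1\big)\cos Z\big\|_{H^5}\le C_0\de^2 .
\end{equation}
The aim of this section is the following result.

\begin{proposition}\label{prop.fl}
Let $\vps>0$.
\begin{itemize}
\item[(i)] If $0\le\ga<13/14$, there is $\de_*>0$ such that every $\de$-ancient solution with $0<\de\le\de_*$ extends as a smooth solution up to a time at which its density is $\vps$-clustered.
\item[(ii)] If $0\le\ga\le1$, there are smooth solutions of \eqref{eul} that are arbitrarily close to $(1,0,1)$ in $L^\infty$ at one time and $\vps$-clustered at a later time.
\end{itemize}
\end{proposition}

We use the standard theory of symmetric hyperbolic systems \cite{Ma}: local existence, continuous dependence on the data, and persistence of smoothness as long as the $C^1$ norm is bounded and $\rho,T$ stay away from zero.

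Let $m\in\T$ be the mass coordinate, defined by $dm=\rho\,dZ-\La\rho u\,ds$, and let $V=1/\rho$. Then $\av V=1$, and \eqref{eul} reads
\begin{equation}\label{lag}
V_s=\La u_m,\qquad u_s+\tfrac12u+\La p_m=0,\qquad p_s+KV_s=J,
\end{equation}
where $K=5p/(3V)$ and $J=(pV)^\si-p$. In the rest of this section, means are taken in $m$.

\subsection{Linear growth}

\begin{lemma}\label{lem.lin}
Let $0\le\ga\le1$, and let $U^\de$ be $\de$-ancient solutions with $\de\to0$. For every $s_1\ge s_0$ they extend to $s_1$ when $\de$ is small, and
\[
\de^{-1}\big(\rho^\de-1,\,u^\de,\,p^\de-1\big)(s_1)\to\big(\hat r\cos Z,\ \hat u\sin Z,\ \hat\pi\cos Z\big)(s_1)\quad\text{in }H^4 .
\]
The functions $\hat r,\hat u,\hat\pi$ depend only on $s$ and $\ga$, and $e^{-\la s}\hat r(s)\to c_\infty>0$ as $s\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{anc} and the standard theory, $\de^{-1}(U^\de-(1,0,1))$ is bounded in $H^5$ on $(-\infty,s_1]$. Every limit point solves the linearized system and equals $(\frac\ga2,0,-1)\cos Z+O(\La)$ as $s\to-\infty$.

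There is at most one such solution. Indeed, the $n$-th Fourier coefficient $d$ of the difference of two of them satisfies $d=O(\La)$ and $d_s=\mathsf Jd+O(n\La|d|)$. Here $\mathsf J$ is a constant triangular matrix with eigenvalues $0,-\frac12,-\frac\ga2$, so $|e^{s\mathsf J}|\le C(1+s)$ for $s\ge0$. Duhamel's formula from $-\infty$ then gives $d=0$.

It remains to exhibit this solution. With the ansatz in the statement and $D=d/ds$, the linearization of \eqref{lag} is
\[
D\hat r=-\La\hat u,\qquad D\Big(D-\frac\ga2\Big)\hat r=-\La^2\hat\pi,\qquad\Big(D+\frac\ga2\Big)\hat\pi=\frac53(D-\la)\hat r .
\]
We look for $\hat r=\sum_jr_j\La^{2j}$ and $\hat\pi=\sum_j\pi_j\La^{2j}$ with $r_0=\ga/2$ and $\pi_0=-\si$. Put $b=\ga/(2+2\ga)$ and $e=\la/(1+\ga)$. The equations become
\[
(1+\ga)^2(j+1)(j+1-b)\,r_{j+1}=-\pi_j,\qquad (j+b)\,\pi_j=\tfrac53(j-e)\,r_j .
\]
The second relation holds for $j=0$. With $x=5\La^2/(3(1+\ga)^2)$ we obtain
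\[
\hat r=\tfrac\ga2\,{}_1F_2(-e;1-b,b;-x)\quad(\ga>0),\qquad \hat r=\la x\,{}_1F_2(1-\la;2,2;-x)\quad(\ga=0).
\]
By \cite[Section 16.11]{DLMF}, for these parameters and $x\to+\infty$,
\[
{}_1F_2(a_1;b_1,b_2;-x)=\frac{\Gamma(b_1)\Gamma(b_2)\,x^{-a_1}}{\Gamma(b_1-a_1)\Gamma(b_2-a_1)}\big(1+O(x^{-1})\big)+O\big(x^{(a_1-b_1-b_2+1/2)/2}\big).
\]
In both cases all arguments of $\Gamma$ are positive, and the last term contributes $o(1)$ to $\hat r$. So $\hat r$ is asymptotic to a positive multiple of $x^e$, that is, of $e^{\la s}$.
\end{proof}

\subsection{The isobaric equation}
If $p=P(s)$ were uniform, then $\Fx=(\CV,P)$ with $\CV=V$ would solve $\Fx_s=\CN(\Fx)$, where
\begin{equation}\label{iso}
\CN(\CV,P)=\Big(\tfrac35P^{\si-1}\CV\big(\CV^\si-\av{\CV^{1+\si}}\big),\ \ P^\si\,\av{\CV^{1+\si}}-P\Big).
\end{equation}
We regard $\CN$ as a smooth vector field on the positive elements of $H^1(\T)\times\R$ with $\av\CV=1$. Its linearization at $\Fx_e=(1,1)$ is the diagonal map with entries $\la$ and $-\ga/2$. For $|q|<1$ put
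\[
\CV_q=\frac{(1+q\cos m)^{-1/\si}}{I(q)},\qquad I(q)=\av{(1+q\cos m)^{-1/\si}} .
\]

\begin{lemma}\label{lem.iso}
The pair $(\CV_q,P)$ solves $\Fx_s=\CN(\Fx)$ if
\begin{equation}\label{qP}
q_s=\la qP^{\si-1}I(q)^{-\si},\qquad P_s=P^\si\,\av{\CV_q^{1+\si}}-P .
\end{equation}
If $q\in(0,1)$ and $P>0$ initially, then $q$ reaches every larger value below $1$ in finite time. For $q$ close to $1$, the density with specific volume $\CV_q$ is $\vps$-clustered. Finally, one solution $\Fx^*(\tau)$ of this form satisfies
\begin{equation}\label{unst}
\Fx^*(\tau)=\Fx_e-c_\infty e^{\la\tau}(\cos m,0)+O(e^{2\la\tau})\quad\text{as }\tau\to-\infty .
\end{equation}
\end{lemma}

\begin{proof}
Up to terms independent of $m$, we have
\[
\pa_s\log\CV_q=\frac{q_s}{\si q}\,(1+q\cos m)^{-1},\qquad \CV_q^\si=I^{-\si}(1+q\cos m)^{-1}.
\]
So under \eqref{qP} the two sides of the equation for $\CV$ differ by a multiple of $\CV_q$. Both have mean zero, hence they agree.

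While $q\le q_1<1$, we have $1\le\av{\CV_q^{1+\si}}\le C$. If $\ga>0$, then $P$ stays in a compact subset of $(0,\infty)$. If $\ga=0$, then $P^{\si-1}=1$ and the equation for $P$ is linear. In both cases $q_s\ge cq$.

Since $\si\le1$, we have $I(q)\to\infty$ as $q\to1$. Hence $\CV_q\to0$ uniformly on $|m|\le\pi(1-\vps)$. This set carries the fraction $1-\vps$ of the mass, and its length in $Z$ is the integral of $\CV_q$ over it.

Finally, \eqref{unst} is a time translate of the branch $q>0$ of the unstable manifold of \eqref{qP} at $(0,1)$, because $\CV_q=1-\si^{-1}q\cos m+O(q^2)$ and $\av{\CV_q^{1+\si}}=1+O(q^2)$.
\end{proof}

\subsection{Separation of the sound waves}
Given a smooth solution of \eqref{lag}, we define the slow variables $\Fx=(\CV,P)$ by
\[
P=\big(\av{Vp^{3/5}}\big)^{5/3},\qquad \CV=V(p/P)^{3/5}.
\]
To define the fast variables, consider the following functionals of $(V,p)$:
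\[
j_0=\av{J/K}\big/\av{1/K},\qquad \CY=\frac{J-j_0}{K},\qquad \CF=\frac\ga2\CY-D\CY[\CY,j_0].
\]
Here $D\CY[V',p']$ is the derivative of $\CY$ in the direction $(V',p')$. These functionals are smooth on the positive elements of $H^1\times H^1$ and vanish at $(1,1)$. Both $\CY$ and $\CF$ have mean zero. With $\pa_m^{-1}$ the primitive of mean zero, set
\[
\phi=K(V_s-\CY)=j_0-p_s,\qquad\zeta=\La p_m-\La^{-1}\pa_m^{-1}\CF,\qquad A^2=\int_\T\big(\phi_m^2+K\zeta_m^2\big)\,dm .
\]
Since $\av{\phi/K}=\av\zeta=0$, the quantity $A$ controls the $H^1$ norms of $\phi$ and $\zeta$. Finally, put
\[
\sn=\|V-1\|_{H^1}+\|p-1\|_{H^1}+A,\qquad \la'=\frac{\ka-\la}{2}=\frac{8\ga-1}{20}.
\]

\begin{lemma}\label{lem.snd}
Suppose that $\sn\le C_1$ and $V,p\ge1/C_1$. Then, with $C$ depending on $C_1$,
\begin{equation}\label{slow}
\|V-\CV\|_{H^1}+\|p-P\|_{H^1}+\|\Fx_s-\CN(\Fx)\|\le C\La^{-1}\sn\qquad(\La\ge1).
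\end{equation}
For $\La$ large, $\widetilde A^2=A^2+(\ka+\la)\La^{-1}\int\phi\zeta_m\,dm$ equals $A^2(1+O(\La^{-1}))$, and
\begin{equation}\label{fast}
\widetilde A_s\le(\la'+C\sn)\widetilde A+C\La^{-1}\sn .
\end{equation}
The solution stays smooth as long as the hypotheses hold.
\end{lemma}

\begin{proof}
By the definitions, $\|V_s\|_{H^1}+\|p_s\|_{H^1}+\|\CF\|_{H^1}+\|\CF_s\|_{H^1}\le C\sn$ and $\|p_m\|_{H^1}\le C\La^{-1}\sn$. Since $\av V=1$, the number $P$ lies between $\min p$ and $\max p$. This bounds the first two terms of \eqref{slow}. The last equation of \eqref{lag} is equivalent to
\begin{equation}\label{ent}
\pa_s\log(Vp^{3/5})=\tfrac35\big(p^{\si-1}V^\si-1\big).
\end{equation}
Replacing $(V,p)$ by $(\CV,P)$ on the right side gives \eqref{iso}, and \eqref{slow} follows.

Under the hypotheses, $u_m$ and $p_m$ are bounded in $L^\infty$. Differentiating \eqref{ent} in $m$ then bounds $V_m$ on bounded time intervals. Hence the solution stays smooth.

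To prove \eqref{fast}, note that \eqref{lag} gives $V_{ss}=\frac\ga2V_s-\La^2p_{mm}$. Insert $V_s=\CY+\phi/K$ and $\CY_s=D\CY[\CY,j_0]+D\CY[\phi/K,-\phi]$. The term $\CF$ then cancels by the definition of $\zeta$, and we get
\begin{equation}\label{wave}
\phi_s+\La K\zeta_m=\CG\phi,\qquad \zeta_s+\La\phi_m=\ka\zeta+\La^{-1}\pa_m^{-1}(2\ka\CF-\CF_s),
\end{equation}
where
\[
\CG\phi=\frac\ga2\phi-K\,D\CY[\phi/K,-\phi]+\frac{K_s}{K}\phi .
\]
At $(V,p)=(1,1)$ we have $K=5/3$, and $K\,D\CY[V',p']=\si V'+(\si-1)p'$ up to a constant. Since $\frac\ga2-\frac35\si-(1-\si)=-\la$, it follows that
\[
\|\pa_m(\CG\phi+\la\phi)\|_{L^2}\le C\sn A .
\]
Now differentiate $A^2$ and the cross term by means of \eqref{wave}. In $A^2$ the terms of order $\La$ cancel after one integration by parts. We obtain
\begin{align*}
\frac12\frac d{ds}A^2&=-\la\int\phi_m^2+\ka\int K\zeta_m^2+O(\sn A^2+\La^{-1}\sn A),\\
\frac d{ds}\Big(\La^{-1}\int\phi\zeta_m\Big)&=\int\phi_m^2-\int K\zeta_m^2+O(\La^{-1}\sn A).
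\end{align*}
Adding $(\ka+\la)/2$ times the second line to the first gives $\la'A^2$ as the main term. This proves \eqref{fast}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.fl}]
The proof has three steps.

\step{Step 1. Bounded time intervals.}
Fix a solution of \eqref{qP} on a compact time interval. Consider smooth solutions of \eqref{lag} for which, at the starting time, $\La\to\infty$, $A\to0$, and $\Fx$ tends to the initial value of $(\CV_q,P)$. While $A\le1$ and $\Fx$ stays near this orbit, Lemma \ref{lem.snd} gives $\widetilde A_s\le C\widetilde A+C\La^{-1}$ and $\Fx_s=\CN(\Fx)+O(\La^{-1})$. By Gronwall's inequality and continuity, these solutions exist on the whole interval, and $(V,p)\to(\CV_q,P)$ in $H^1$.

For (ii), start at a large value $\La_1$ of $\La$ with $V=\CV_{q_1}$, $p=1$, $\La_1u_m=\CY$ and $\av u=0$, where $q_1>0$ is small. Then $\phi=0$ and $A=O(\La_1^{-1})$. The claim follows from the preceding paragraph and Lemma \ref{lem.iso}.

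\step{Step 2. The growth phase.}
For (i) it suffices to consider a sequence of $\de$-ancient solutions with $\de\to0$. The assumption $\ga<13/14$ means exactly that $\la'<\la$. Define $\tau$ by $e^{\la\tau}=\de e^{\la s}$, and put $\sn_1=\|\Fx-\Fx_e\|+\widetilde A$. For small $\sn$ and large $\La$, estimate \eqref{slow} shows that $\sn_1$ is comparable to $\sn$. Lemma \ref{lem.snd} then gives
\[
\frac d{ds}\sn_1\le(\la+C\sn_1+C\La^{-1})\,\sn_1 .
\]
At a fixed large time $s_1^0$ we have $\sn_1\le C\de$, by Lemma \ref{lem.lin}. The function $\La^{-1}$ is integrable in $s$. So by a continuity argument there is $\tau_0$, independent of $\de$, such that the solution exists and
\begin{equation}\label{grow}
\sn\le C\de e^{\la s}=Ce^{\la\tau}\qquad\text{for }s\ge s_1^0,\ \tau\le\tau_0 .
\end{equation}
Choose $\la''$ with $\max\{\la',\la-\ka\}<\la''<\la$. Inserting \eqref{grow} into \eqref{fast} gives $\widetilde A\le C\de e^{\la''s}$. Hence $A\to0$ and $\La\to\infty$ at $\tau=\tau_0$.

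\step{Step 3. Identification of the limit.}
Let $d=\|\Fx-\Fx^*(\tau)\|$. By \eqref{slow}, \eqref{unst} and \eqref{grow},
\[
d_s\le(\la+Ce^{\la\tau})\,d+C\La^{-1}e^{\la\tau}.
\]
For any fixed $s_1\ge s_1^0$, therefore,
\[
d|_{\tau=\tau_0}\le C\big(\de^{-1}e^{-\la s_1}d(s_1)+\La(s_1)^{-1}\big),
\]
with $C$ independent of $s_1$ and $\de$. At $s=s_1$, Lemma \ref{lem.lin} gives $V=1-\de\hat r\cos m+o(\de)$ and $\av p=1+o(\de)$. Together with \eqref{slow} and \eqref{grow}, this yields
\[
\limsup_{\de\to0}\,d|_{\tau=\tau_0}\le C\,|e^{-\la s_1}\hat r(s_1)-c_\infty|+C\La(s_1)^{-1}.
\]
The right side tends to zero as $s_1\to\infty$. Thus $\Fx\to\Fx^*(\tau_0)$ at $\tau=\tau_0$. Step 1 and Lemma \ref{lem.iso} now prove (i).
\end{proof}

\section{Hydrodynamic limit}\label{sec.hyd}

In this section we justify \eqref{eul} on a bounded interval $[s_0,s_1]$, on which $a=a_*e^{-\ga(s-s_0)/2}$. Note that $c_\al=1+O(a_*^2)$.

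\begin{proposition}\label{prop.hyd}
Let $0\le\ga\le1$. Let $U$ range over a set of solutions of \eqref{eul} on $[s_0,s_1]$ that is bounded in $C^\infty$, with $\rho$ and $T$ bounded away from zero. Let $f(s_0)\ge0$ be symmetric, with
\[
\|f(s_0)-M_{U(s_0)}-a_*f_1[U(s_0)]\|_{H^1_Z\FH}\le C_2a_*^2 .
\]
If $a_*$ is small enough, then \eqref{sbe} has a non-negative solution on $[s_0,s_1]$, and
\[
\sup_{s,Z}\|f-M_U\|_\FH\le Ca_* .
\]
\end{proposition}

\begin{proof}
Write $M=M_U$ and $\CL=\CL_M$.

\step{Step 1. The approximate solution.}
By \eqref{f1eq}, the system \eqref{eul} says precisely that $\CD M-\xi_2\pa_{\xi_1}f_1$ is microscopic. We can therefore define
\[
f_2=\CL^{-1}\big\{Q(f_1,f_1)+\xi_2\pa_{\xi_1}f_1-\CD M\big\},\qquad f_c=af_1+a^2f_2 .
\]
By Lemma \ref{lem.inv} and scaling, $f_1$, $f_2$ and their derivatives belong to $\sqrt M\mathscr S$, uniformly in $(s,Z)$. Moreover, $f_2$ is even in $\xi_1$ and in $\xi_2$. A direct computation gives
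\[
\CB(M+f_c)-Q(M+f_c,M+f_c)=a^3r_3+a^4r_4,
\]
where
\[
r_3=(\CD-\tfrac\ga2)f_1-\xi_2\pa_{\xi_1}f_2-\tQ(f_1,f_2).
\]
The functions $r_3$, $r_4$ and their $Z$-derivatives are bounded in $\|\cdot\|_M$. Since $r_3$ is odd in $\xi_1$ and in $\xi_2$, it is microscopic.

\step{Step 2. Decomposition of the remainder.}
Let $N_a=a_*^{-1/4}$ and $\mathfrak d=(1-\chi_{N_a})\lag\xi\rag^3$. We write $f-M-f_c=R_1+R_2$ and $R_2^\flat=\chi_{N_a}R_2$, where $R_2(s_0)=0$ and
\begin{align}
(\CB+\CL+\mathfrak d)R_2&=\tQ(f_c,R_2)+Q(R_2^\flat,R_2^\flat)-a^3r_3-a^4r_4+N\chi_NR_1,\label{R2}\\
(\CB+\CL+N\chi_N)R_1&=\tQ(f_c+R_2,R_1)+Q(R_1,R_1)+\mathfrak dR_2+Q(R_2,R_2)-Q(R_2^\flat,R_2^\flat).\label{R1}
\end{align}
Given the local solution $f$, equation \eqref{R2} with $R_1=f-M-f_c-R_2$ determines $R_2$ locally in time, by the argument of Lemma \ref{lem.loc}. Then \eqref{R1} follows. Both parts are symmetric. Put
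\[
y_1^2=\sum_{j=0}^1\int_\T\|(a_*\pa_Z)^jR_1\|_\FH^2\,dZ,\qquad y_2^2=\sum_{j=0}^1\int_\T\|(a_*\pa_Z)^jR_2\|_M^2\,dZ .
\]
Initially $y_1\le Ca_*^2$ and $y_2=0$. We work under the a priori assumption $y_1+y_2\le a_*^{7/4}$. Since $|\pa_Z\log M|\le CN_a^2\le C/a_*$ on the support of $R_2^\flat$, the Sobolev inequality gives
\begin{equation}\label{sob}
\sup_Z\|R_1\|_\FH\le Ca_*^{-1/2}y_1,\qquad\sup_Z\big(\|R_2\|_\FX+\|R_2^\flat\|_M\big)\le Ca_*^{-1/2}y_2 .
\end{equation}

\step{Step 3. The polynomial part.}
Apply $(a_*\pa_Z)^j$ to \eqref{R1} and test in $\FH$. The transport terms contribute $O(a)y_1^2$. By \eqref{bil1} and \eqref{sob}, the commutator with $\CL$ and the terms that contain $R_1$ on the right are absorbed by \eqref{coe}. The remaining terms contain the factor $R_2-R_2^\flat$. Their $\FY$ norms are $O(e^{-cN_a^2})$, by the Gaussian decay of $M$. Hence $a_*^2\frac d{ds}y_1^2+cy_1^2\le Ca_*^{20}$, and
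\begin{equation}\label{y1}
y_1(s)\le Ca_*^2e^{-c(s-s_0)/a_*^2}+Ca_*^{10}.
\end{equation}

\step{Step 4. The Gaussian part.}
Let $g=(a_*\pa_Z)^jR_2$ with $j=0$ or $1$. In this step the norms include integration over $\T$. We have
\[
2\iint\frac{g\,\CB g}{M}=c_\al a^2\frac d{ds}\|g\|_M^2+\iint\frac{b\,g^2}{M},\qquad b=a\frac{\xi_1\xi_2}{T}+O(a^2\lag\xi\rag^3).
\]
On $|\xi|>N_a$, the term with $b$ is absorbed by $\mathfrak d$. By symmetry, $g-g^\perp$ is a combination of $M$, $\xi_3M$ and $|\xi|^2M$, so
\[
\int_{|\xi|\le N_a}\xi_1\xi_2\,(g-g^\perp)^2M^{-1}d\xi=0 .
\]
The region $|\xi|\le N_a$ therefore contributes at most
\[
Ca^2\|g\|_M^2+Ca\|g\|_M\|g^\perp\|_M+Ca^{1/2}\|g^\perp\|_M^2 .
\]

The first three terms on the right of \eqref{R2}, their derivatives, and the commutator $a_*\tQ(\pa_ZM,R_2)$ are all microscopic. They are thus tested only against $g^\perp$. Let $y_\perp$ be the sum over $j$ of the norms $\|g^\perp\|_{M,+}$. By \eqref{bil2} and \eqref{sob}, the $\|\cdot\|_{M,-}$ norms of these terms are at most
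\[
Ca(y_2+y_\perp)+CN_a^{1/2}a_*^{-1/2}y_2^2+Ca^3\le Ca(y_2+y_\perp)+Ca^3 .
\]
Using \eqref{gap} and Young's inequality, we arrive at
\[
a_*^2\frac d{ds}y_2^2\le Ca_*^2y_2^2+Ca_*^6+Cy_1y_2 .
\]
By \eqref{y1}, $\int a_*^{-2}y_1\,ds\le Ca_*^2$. Gronwall's inequality gives $y_2\le Ca_*^2$. This improves the a priori assumption, and Lemma \ref{lem.loc} continues the solution up to $s_1$. The stated bound follows from \eqref{sob}.
\end{proof}

\section{The early stage}\label{sec.early}

We now treat the interval $0\le\ell\le\ell_0$, where $\ell_0$ is defined by $\La(\ell_0)=\La_0$. The small constant $\La_0=e^{\ka s_0}$ is fixed in Lemma \ref{lem.early}, and $\ell_0\to\infty$ as $L\to\infty$. For a function on $\T$ with scalar values, or with values in one of our velocity spaces, define
\[
|g|_\vr^2=\sum_{n\in\mathbb Z}\lag n\rag^4e^{2\vr\lag n\rag}\|\hat g_n\|^2,\qquad |g|_{\vr,*}^2=\sum_{n\in\mathbb Z}\lag n\rag^5e^{2\vr\lag n\rag}\|\hat g_n\|^2 .
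\]
Velocity norms are those of $\FH$ unless we indicate otherwise. The weight $e^{\vr\lag n\rag}$ is submultiplicative. So the usual product and composition estimates in $H^{3/2}$, $H^2$ and $H^{5/2}$ carry over, with constants independent of $\vr\ge0$, for analytic functions of small arguments.

\subsection{Macroscopic and microscopic equations}
In this section $U$ denotes the fields of $f$ itself. We write, as in \cite{LYY} but with the first correction removed,
\[
f=M_U+af_1[U]+h,\qquad r=\rho-1 .
\]
Then $h$ is microscopic. The moments of \eqref{sbe} are the equations \eqref{eul} with three changes. The momentum flux is increased by $\int\xi_3^2h$. The energy flux is increased by $\frac12\int\xi_3|\xi|^2h$. The right side of the last equation becomes $c_\al^{-1}(\frac32T^\si-a^{-1}\int\xi_1\xi_2h)$.

We replace $T$ by a better unknown $\vt$. If $\ga>0$, let
\[
\vt=\log T+\frac2\ga\log\rho .
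\]
If $\ga=0$, let $\nu=\frac23+c_\al\al^2$ and
\[
\varphi=|\xi|^2-\frac{2\al}\nu\xi_1\xi_2+\frac{2\al^2}{\nu^2}\xi_2^2,\qquad\CT=\int\varphi f\,d\xi,\qquad\vt=\CT-\int\varphi(\mu+\al\Phi)\,d\xi .
\]
Put $W=(r,u,\vt)$. In both cases $(U-(1,0,1),h)\mapsto(W,h)$ is an analytic change of variables that fixes the origin, uniformly for small $\al$.

We call \emph{flux term} a finite sum of expressions $\Psi_1\,\pa_Z\Psi_2$, where $\Psi_1,\Psi_2$ are analytic functions of $W$ and of finitely many moments of $h$ of order at most three. Here $\Psi_2$ is scalar, and $\Psi_1$ is scalar or $\FH$-valued. Any flux term is denoted by $\mathfrak f$. For small $|W|_\vr+|h|_\vr$, the product estimates give
\begin{equation}\label{flux}
|(\mathfrak f,g)_\vr|\le C\big(|W|_{\vr,*}+|h|_{\vr,*}\big)|g|_{\vr,*},\qquad|\mathfrak f|_{\vr-1/4}\le C\big(|W|_\vr+|h|_\vr\big).
\end{equation}
The moment equations take the form
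\begin{equation}\label{mac}
r_\ell=\La\mathfrak f,\qquad u_\ell+\tfrac12u=\La\mathfrak f,\qquad\vt_\ell=\CH+\La\mathfrak f .
\end{equation}
For $\ga>0$,
\begin{equation}\label{H1}
\CH=e^{-\ga\vt/2}-1-\frac{2}{3a\rho T}\int\xi_1\xi_2h\,d\xi .
\end{equation}

For $\ga=0$, let $P_{ij}=\int\xi_i\xi_jf$. The second moments of $Q$ are explicit \cite[Proposition 4.10]{JNV}. With the normalization \eqref{visc},
\[
\int\xi_i\xi_jQ(f,f)\,d\xi=-\tfrac23\rho\,(P_{ij}-p\de_{ij}),\qquad i,j\in\{1,2\}.
\]
Test \eqref{sbe} with $\varphi$. If $\rho=1$ and $u=0$, the coefficients of $P_{12}$ and $P_{22}$ vanish by the choice of $\varphi$, and that of $\int|\xi|^2f$ vanishes by \eqref{cal}. What remains in general is
\begin{equation}\label{H0}
c_\al\CH=\frac{4r}{3\nu}\Big(\frac{P_{12}}\al-\frac{P_{22}-p}\nu\Big)-\frac{4\rho u^2}{9\nu^2},
\end{equation}
where $P_{12}=-\frac32\al T+\int\xi_1\xi_2h$ and $P_{22}-p=\int\xi_2^2h$.

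Finally, by \eqref{f1eq},
\[
(\CB+\CL_{M_U})h=\tQ(af_1,h)+Q(h,h)+a^2\big\{Q(f_1,f_1)+\xi_2\pa_{\xi_1}f_1-c_\al\CD(M_U+af_1)\big\}.
\]
We eliminate $U_\ell$ by the moment equations and use Lemmas \ref{lem.coe} and \ref{lem.inv}. For small $|W|_\vr+|h|_\vr+a$, this gives
\begin{equation}\label{mic}
(\CB+\CL_\mu)h=\CS+a^2\La\mathfrak f,\qquad|\CS|_{\vr,\FY}\le C\big(|W|_\vr+|h|_\vr+a\big)|h|_{\vr,\FX}+Ca^2 .
\end{equation}

\subsection{Estimates uniform in the period}

\begin{lemma}\label{lem.early}
There are $\La_0,\eta_0,C_1>0$ with the following property. Let $\eta\le\eta_0$, $\vr_0\ge1$ and $\ell_0\ge1$. Let $f(0)\ge0$ be symmetric, with
\[
|W(0)|_{\vr_0}+|h(0)|_{\vr_0}+\al\le\eta .
\]
If $\ga=0$, assume also that $|r(0)|_{\vr_0}\le\eta/\ell_0$. Then \eqref{sbe} has a non-negative solution on $[0,\ell_0]$, and
\begin{equation}\label{early}
|W|_{\vr_0-1/4}+|h|_{\vr_0-1/4}\le C_1\eta,\qquad|h|_{\vr_0-1/2}\le C\big(a^2+e^{-c\ell/\al^2}\big).
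\end{equation}
\end{lemma}

\begin{proof}
Let $\vr=\vr(\ell)=\vr_0-\int_0^\ell\La^{1/2}$. For small $\La_0$ we have $\vr\ge\vr_0-\frac14$. We omit the subscript $\vr$. We also use the weight
\[
\varpi=1\quad(\ga>0),\qquad\varpi=\ell_0^{-1}+\La^{1/8}\quad(\ga=0).
\]
In both cases $\La^{1/8}\le\varpi\le2$, $0\le\varpi_\ell\le\varpi$ and $\int_0^{\ell_0}\varpi a^2\le C\al^2$. If $\ga=0$, then also $\int_0^{\ell_0}\varpi\le C$.

\step{Step 1. The microscopic part.}
Let $b=\frac12a\xi_1\xi_2+\frac14c_\al a^2|\xi|^2$. Split $h=h_1+h_2$, where $h_2(0)=0$ and
\begin{align*}
(\CB+\CL_\mu+N\chi_N)h_1&=\CS+a^2\La\mathfrak f-bh_2,\\
(\CB-b+\CL_\mu)h_2&=N\chi_Nh_1 .
\end{align*}
We measure $h_1$ in $\FH$ and $h_2$ in $L^2(\mu^{-1}d\xi)$. All coefficients on the left are independent of $Z$, so we can estimate each Fourier mode separately. The term $\La\xi_3\pa_Z$ is skew in both spaces. The term $b$ cancels the derivative of the weight $\mu^{-1}$, and $\|bh_2\|_\FY\le Ca\|h_2\|_\mu$. The five moments of $h_2$ are the negatives of those of $h_1$, so \eqref{gap} gives
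\[
\int\CL_\mu h_2\,h_2\,\mu^{-1}d\xi\ge c\|h_2\|_\mu^2-C\|h_1\|_\FH^2 .
\]
Let $[h]^2=|h_1|^2+c_1|h_2|^2$ with a small fixed $c_1>0$, and define $[h]_*$ likewise. Then $|h|\le C[h]$ and $|h|_\FX\le|h_1|_\FX+C|h_2|$. Put $\CE_*=|W|_*^2+[h]_*^2$. As long as $|W|+[h]+a$ is small, \eqref{coe}, \eqref{flux} and \eqref{mic} give
\begin{equation}\label{eh}
\frac12\frac d{d\ell}[h]^2+\La^{1/2}[h]_*^2+\frac c{a^2}[h]^2\le Ca^2+C\La\CE_* .
\end{equation}

Let $\eta_1$ be a large multiple of $\eta$, to be chosen below. We make the a priori assumption
\begin{equation}\label{boot}
\sup\big(|W|^2+[h]^2\big)+\int\La^{1/2}\big(|W|_*^2+\varpi[h]_*^2\big)\,d\ell\le\eta_1^2 .
\end{equation}
Since $\varpi\ge\La^{1/8}$ and $\La$ increases, this implies
\begin{equation}\label{loss}
\int_0^\ell\La\CE_*\le\La(\ell)^{3/8}\eta_1^2 .
\end{equation}
We integrate \eqref{eh} twice: once with the factor $\exp(c\int a^{-2})$, and once with the factor $\varpi$. The result is
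\begin{equation}\label{bh}
\sup\,[h]^2+\int\varpi\big(\La^{1/2}[h]_*^2+a^{-2}[h]^2\big)\,d\ell\le C\big(\eta^2+\La_0^{3/8}\eta_1^2\big).
\end{equation}

\step{Step 2. The macroscopic part.}
From \eqref{mac}, \eqref{flux} and \eqref{loss},
\begin{multline}\label{bW}
\sup|W|^2+\int\big(|u|^2+\La^{1/2}|W|_*^2\big)\,d\ell\\
\le C\big(\eta^2+\La_0^{3/8}\eta_1^2\big)+C\sup_\ell\int_0^\ell(\CH,\vt)_\vr .
\end{multline}
If $\ga>0$, then \eqref{H1} gives
\[
(\CH,\vt)_\vr\le-\frac\ga4|\vt|^2+\frac Ca[h]|\vt|\le\frac C{a^2}[h]^2,
\]
and the integral of this is controlled by \eqref{bh}.

If $\ga=0$, the equation for $r$ and \eqref{loss} give
\[
|r|\le|r(0)|+C\La^{3/16}\eta_1\le\big(\eta+C\La_0^{1/16}\eta_1\big)\varpi .
\]
The equation for $u$ gives $\int|u|^2\le C\eta_1^2$. By \eqref{H0}, $|\CH|\le C|r|(1+[h]/a)+C|u|^2$. So \eqref{bh} and the Cauchy--Schwarz inequality yield
\[
\int|\CH|\,d\ell\le C\big(\eta+\La_0^{1/16}\eta_1+\eta_1^2\big).
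\]

In both cases, the left side of \eqref{boot} is at most $C(\eta\eta_1+\La_0^{1/16}\eta_1^2+\eta_1^3)$. We choose $\La_0$ small, then $\eta_1/\eta$ large, and finally $\eta_0$ small, so that this is at most $\eta_1^2/2$. Lemma \ref{lem.loc} and a continuity argument give the solution on $[0,\ell_0]$ and the first bound in \eqref{early}.

\step{Step 3. Relaxation of $h$.}
Repeat Step 1 with the fixed radius $\vr_0-\frac12$. By the second estimate in \eqref{flux}, the flux term is now bounded and can be included in $\CS$. Thus
\[
\frac d{d\ell}[h]^2+\frac c{a^2}[h]^2\le Ca^2 .
\]
Since $a\le\al$ and $|a_\ell|\le a$, this gives the second bound in \eqref{early}.
\end{proof}

\subsection{The limit of long periods}

\begin{proposition}\label{prop.early}
Let $0\le\ga\le1$. There are $\al_0,\de_*,C_0>0$ with the following property. Fix $0<\de\le\de_*$. Consider a sequence of problems \eqref{be}, \eqref{data} with admissible $F_*$ and with $\ell_0\to\infty$, of one of the following two kinds.
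\begin{itemize}
\item $\ga>0$: the number $\al\le\al_0$ and the profile $F_*$ are fixed, $\|F_*-\mu\|_\FH\le\al_0$, and $\de_1=\ga\de/2$.
\item $\ga=0$: $\al\to0$, $F_*\to\mu$ in $\FH$, and $\de_1=\de/\ell_0$.
\end{itemize}
Then, for all late members of the sequence, a non-negative solution exists up to $s=s_0$, where $a\to0$ and $\|h\|_{H^1_Z\FH}\le Ca^2$. Along a subsequence, $U(s_0)$ converges in $C^\infty$ to the value at $s_0$ of a $\de$-ancient solution of \eqref{eul}.
\end{proposition}

\begin{proof}
Initially $U=(1+\de_1\cos Z,0,1)$ and $|h|_2\le C(\al+\|F_*-\mu\|_\FH)$. So Lemma \ref{lem.early} applies with $\vr_0=2$. For $\ell\ge1$ it gives $|h|_{3/2}\le Ca^2$. By \eqref{mac} and \eqref{flux},
\begin{equation}\label{ru}
|r-r(0)|_{3/2}+|u|_{3/2}\le C\La .
\end{equation}

\step{Step 1. The bound $|W|\le C\de$.}
If $\ga=0$, we may take $\eta=C\de$ in Lemma \ref{lem.early}, and the bound follows.

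If $\ga>0$, then \eqref{mac} and \eqref{H1} show that $\vt$ is damped, with a forcing of size $|h|/a+\La$. Hence $|\vt|_{3/2}\le C(e^{-c\ell}+\La)$. At $\ell=\ell_0/2$, therefore,
\[
|W|_{3/2}+|h|_{3/2}+a\le C\de+o(1).
\]
Restarted at this time, \eqref{sbe} has the same form, with $\al$ replaced by $a(\ell_0/2)$. A second application of Lemma \ref{lem.early} gives $|W|_{5/4}\le C\de$ on $[\ell_0/2,\ell_0]$.

\step{Step 2. Passage to the limit.}
On compact subsets of $s\le s_0$, the fields are bounded in an analytic norm, and $h/a\to0$. Their time derivatives are bounded by the moment equations. So a subsequence converges in $C^\infty(\T)$, locally uniformly in $s$, to a solution $U^\de$ of \eqref{eul} on $(-\infty,s_0]$. It satisfies $|U^\de-(1,0,1)|_1\le C\de$ and has mean density one.

\step{Step 3. The limit at $s=-\infty$.}
If $\ga>0$, then \eqref{ru} and the bound on $\vt$ show that $U^\de$ tends to
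\[
U_-=(\rho_-,0,\rho_-^{-2/\ga}),\qquad\rho_-=1+\tfrac\ga2\de\cos Z .
\]
If $\ga=0$, then $\CT=3\rho T+O(\al+u^2)$ and $\CT(0)=3+O(\al+\ell_0^{-1})$. Write $r_0=\ell_0^{-1}\de\cos Z$. By \eqref{H0} and \eqref{ru}, pointwise in $Z$,
\[
\CT_\ell=-r_0\CT+O\Big(\ell_0^{-1}\big(\al+\ell_0^{-1}+\al^{-1}|h|_{3/2}\big)+\La\Big).
\]
By \eqref{early}, $\int_0^{\ell_0}\al^{-1}|h|_{3/2}\,d\ell\le C\al\ell_0$. Integrating, we get
\[
\CT=3e^{-r_0\ell}+O(\al+\ell_0^{-1}+\La).
\]
For fixed $s$ we have $\ell/\ell_0\to1$. Thus $U^\de$ tends to $U_-=(1,0,e^{-\de\cos Z})$ as $s\to-\infty$.

In both cases $U_-$ satisfies the second condition in \eqref{anc}. In the equations for $U^\de$, the flux terms are $O(\de\La)$. Integration from $-\infty$ gives $\rho-\rho_-=O(\de\La)$ and $u=O(\de\La)$ in $H^5$, where $\rho_-=1$ if $\ga=0$. If $\ga>0$, the damped equation for $\vt$ gives $\vt=O(\de\La)$. If $\ga=0$, we use $(\log T)_s=-r/\rho+O(\de\La)$ instead. This proves the first condition in \eqref{anc}.
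\end{proof}

\section{Proof of the main results}\label{sec.proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $\vps$. Choose $\de>0$ so small that Proposition \ref{prop.early} applies, and that Proposition \ref{prop.fl}(i) applies with $\vps/2$.

Let $\ga>0$. We take $\al_0$ from Proposition \ref{prop.early}, and we decrease $\de$ so that $\de_1=\ga\de/2<\de_0$. If the assertion fails, it fails for this $\de_1$ along a sequence $L\to\infty$.

Let $\ga=0$. If no $\al_0$ has the stated property, there are sequences $\al\to0$, $F_*\to\mu$ and $\de_0>0$, for each member of which the conclusion fails for arbitrarily large $L$. We choose such periods so large that $\ell_0\to\infty$ and $\de_1=\de/\ell_0<\de_0$.

In both cases we have a sequence of problems as in Proposition \ref{prop.early}, none of whose solutions becomes $\vps$-clustered. Along a subsequence, their fields at $s_0$ converge in $C^\infty$ to $U^\de(s_0)$, where $U^\de$ is $\de$-ancient. By Proposition \ref{prop.fl}(i), $U^\de$ is smooth up to a time $s_*$ at which it is $\vps/2$-clustered.

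By continuous dependence, the solutions of \eqref{eul} that start at $s_0$ from the fields of $f$ exist on $[s_0,s_*]$ and converge to $U^\de$ in $C^\infty$. Since $\|h(s_0)\|_{H^1_Z\FH}\le Ca^2$ and $a\to0$, Proposition \ref{prop.hyd} applies. The Boltzmann solutions therefore exist and are non-negative up to $s_*$, and their densities at $s_*$ converge uniformly to $\rho^\de(s_*)$. So they are eventually $\vps$-clustered, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For (i), take from Proposition \ref{prop.fl}(ii) a smooth solution $U$ of \eqref{eul} that becomes $\vps/2$-clustered and whose initial Maxwellian $M$ satisfies $\sup_Z\|M-\mu\|_\FH\le\de_0/2$. Let $\La_1$ be the value of $\La$ at its initial time. With $L$ as in the statement, this time corresponds to $t=0$. Put
\[
F_0=\Big(\sqrt M+\frac{\al f_1}{2\sqrt M}\Big)^2=M+\al f_1+\frac{\al^2f_1^2}{4M}.
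\]
This function is smooth, symmetric and non-negative, and $f_1^2/M$ is a Schwartz function of $\xi$ by Lemma \ref{lem.inv}. For small $\al$, the datum $F_0$ lies within $\de_0$ of $\mu$, and Proposition \ref{prop.hyd} gives the conclusion.

For (ii), choose $s_1\ge s_0$ with $\hat r(s_1)\ge2K\ga$. By Lemma \ref{lem.lin}, every $\de$-ancient solution with $\de$ small enough exists up to $s_1$ and satisfies
\[
\sup_Z|\rho^\de(s_1)-1|\ge K\ga\de=2K\de_1 .
\]
Propositions \ref{prop.early} and \ref{prop.hyd} transfer this bound to the Boltzmann solution for large $L$, exactly as in the preceding proof.
\end{proof}

\end{document}
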